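# AMALGAMS OF TWIN ROOT DATA AND THE LOCALLY FINITE BUILDINGS OF MOUFANG TWINNINGS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. — *We determine the locally finite buildings, of arbitrary Coxeter type, which belong to a Moufang twinning. The main tool is a construction which glues two twin root data along a common Levi subgroup. It extends the right-angled twinnings of Rémy and Ronan to all types, and allows Moufang polygons over unrelated fields to occur in one irreducible twinning.*

**Keywords:** twin buildings, twin root data, Moufang foundations, amalgams, Fuchsian buildings.

## Introduction

J. Tits introduced twin root data in order to describe Kac-Moody groups through their root groups [T3]. A group with such a datum acts on two twinned buildings, which form a *Moufang twinning*. Outside Kac-Moody theory, the classical constructions lie at two extremes [CR, 1.1].

At one extreme the Weyl group is right-angled. Tits constructed Moufang twin trees with prescribed rank one groups [T2, §9]. B. Rémy and M. Ronan proved that a right-angled Fuchsian building is half of a Moufang twinning provided each panel has the size of a projective line [RR1, 4.E.2]. Their published paper covers all right-angled Weyl groups [RR2]. In these examples the ground field may change from one type of panel to the next. S. Bischof has since obtained further examples over $\mathbf F_2$, with exotic commutation relations [B1].

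At the other extreme the Weyl group is *2-spherical*: its Coxeter matrix has no infinite entry. Here one has the twisted groups of J.-Y. Hée [H1], the rigidity theorem of [MR], and B. Mühlherr's existence theory for locally finite twinnings [Mü2].

QUESTION. — *Which buildings belong to a Moufang twinning?*

We answer this for all locally finite buildings. A *Moufang foundation* of type $M=(m_{st})_{s,t\in S}$ consists of a Moufang set for each $s$, and a Moufang $m_{st}$-gon glued to the Moufang sets of $s$ and $t$ whenever $3\le m_{st}<\infty$. Ronan and Tits attach to a foundation $\mathcal F$ an explicit chamber system $\Delta(\mathcal F)$, recalled in 1.C. Our main result is proved in 4.D.

THEOREM. — *Let $M$ be any Coxeter matrix of finite rank. Every finite Moufang foundation of type $M$ is the foundation of a Moufang twinning. A locally finite building of type $M$ belongs to a Moufang twinning if and only if it is isomorphic to $\Delta(\mathcal F)$ for such a foundation $\mathcal F$.*

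Thus the only restrictions on the type and the thicknesses are those visible in rank one and rank two. For 2-spherical $M$ the existence statement goes back to [Mü2], and we claim no novelty in that case. For right-angled $M$, the sufficient condition of Rémy and Ronan is replaced by an exact one (3.C).

COROLLARY. — *A thick right-angled building belongs to a Moufang twinning if and only if panels of the same type have the same cardinality and, for each finite panel cardinality $n$, either $n$ or $n-1$ is a prime power.*

The passage to arbitrary types rests on a gluing theorem, in which root groups need not be finite (2.E).

THEOREM. — *Let two twin root data, of types $S_1$ and $S_2$, have the same Levi subgroup of type $S_0=S_1\cap S_2$. Assume that their parabolic subgroups of type $S_0$ have Levi decompositions, which is automatic when $S_0$ is spherical. Then both are Levi subgroups of one twin root datum of type $S_1\cup S_2$, where $m_{st}=\infty$ for $s\in S_1\setminus S_0$ and $t\in S_2\setminus S_0$.*

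As in [T2] and [RR1], we build parabolic subgroups as semidirect products and amalgamate them. The new point is a recursive definition of their unipotent radicals, which makes the actions of the Levi factors automatic.

By iteration, any compatible family of data on the 2-spherical subsets of $S$ extends to a datum of type $M$ (3.B). This last statement assumes Levi decompositions, a hypothesis which is automatic unless one of four small finite polygons occurs. For infinite panels we obtain only this reduction to the 2-spherical case. Also, we classify buildings, and not the different twinnings of a given building.

Sect. 1 fixes notation and discusses Levi decompositions and foundations. Sect. 2 proves the gluing theorem, and Sect. 3 iterates it. Sect. 4 treats finite foundations. All Coxeter systems have finite rank.

## 1. Twin root data and their Levi subgroups

This section collects the standard facts we use, and isolates the condition under which data can be glued.

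**1.A** *Roots and root groups.* — General references are [AB, Chapters 5 and 8], [Ré] and [T3].

**1.A.1** Let $(W,S)$ be a Coxeter system with matrix $M$. The *roots* are the translates of the subsets $a_s=\{w:\ell(sw)>\ell(w)\}$ of $W$. The complement of a root $a$ is denoted by $-a$, and its reflection by $r_a$. A root is *positive* if it contains $1$.

A pair $\{a,b\}$ is *prenilpotent* if $a\cap b$ and $(-a)\cap(-b)$ are nonempty. Then $(a,b)$ is the set of roots $c\ne a,b$ with $a\cap b\subset c$ and $(-a)\cap(-b)\subset -c$. If $a\neq\pm b$, at least one of $\{a,b\}$ and $\{a,-b\}$ is prenilpotent. If $\{a,b\}$ is prenilpotent and $r_ar_b$ has infinite order, one of the two roots contains the other.

A *residue* of type $J\subset S$ is a coset $R=wW_J$. A root $a$ *cuts* $R$ if both $a$ and $-a$ meet $R$; equivalently, $r_a$ stabilizes $R$. The projection $\mathrm{proj}_R$ maps residues onto residues, and

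$$x\in a\iff \mathrm{proj}_R\,x\in a\qquad\text{whenever $a$ cuts $R$.}\tag{1}$$

The roots cutting $R$ are thereby identified with the roots of $R$. Prenilpotence and intervals are the same in $R$ as in $W$.

**1.A.2** A *twin root datum* of type $M$ is a group $G$ with subgroups $H$ and $U_a$, indexed by the roots, satisfying the following axioms. Here $U_+$ and $U_-$ are generated by the positive and the negative root groups.

- (TRD0) Each $U_a$ is nontrivial, and $H$ normalizes it.
- (TRD1) $[U_a,U_b]\subset\langle U_c:c\in(a,b)\rangle$ for prenilpotent pairs with $a\ne b$.
- (TRD2) For $1\ne u\in U_{a_s}$, some $m(u)\in U_{-a_s}uU_{-a_s}$ conjugates every $U_b$ onto $U_{sb}$. The coset $m(u)H$ depends only on $s$.
- (TRD3) $U_{-a_s}\not\subset U_+$ and $U_{a_s}\not\subset U_-$.
- (TRD4) $H$ and the $U_a$ generate $G$.

Let $n_s$ be one of the elements $m(u)$. Put $N=\langle H,n_s:s\in S\rangle$ and $B_\pm=H\ltimes U_\pm$. Then $N/H=W$, and the two buildings are $G/B_\pm$.

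The *Levi subgroup* $G_J$ is generated by $H$ and the $U_a$ with $a$ cutting $W_J$. It is a twin root datum of type $M|_J$, with subgroups $N_J$ and $U_{J,\pm}$. We put $P_J^\pm=\langle G_J,U_\pm\rangle$. A *Levi embedding* is an isomorphism of a datum onto a Levi subgroup of another which respects $H$ and the indexed root groups.

We use the following known facts.

(F1) The Bruhat and Birkhoff decompositions hold, $B_+\cap B_-=H$, and $\bigcap_{n\in N}nU_\pm n^{-1}=1$. The decompositions give
$$N\cap G_J=N_J,\quad U_\pm\cap G_J=U_{J,\pm},\quad P_J^+\cap P_J^-=G_J,\quad P_J^+P_J^-=B_+W_JB_-.$$

(F2) Let a minimal gallery from $x$ to $y$ leave the roots $c_1,\dots,c_k$ in this order. Then $(c_i,c_j)\subset\{c_l:i<l<j\}$ for $i<j$. The product $U(x,y)=U_{c_1}\cdots U_{c_k}$ is a group, with unique factorization. By a theorem of Tits, $U_+$ is the direct limit of the groups $U(1,y)$ [AB, 8.34 and 8.85].

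(F3) We have $U_+=U_{a_s}\ltimes U^s$, where $U^s$ contains the other positive root groups and is normalized by $n_s$.

By (F2) and induction, a subfamily of the $U_{c_i}$ which is closed under the commutation relations generates its ordered product.

**1.B** *Levi decompositions.* — We express their existence in terms of commutators.

DEFINITION. — *A twin root datum satisfies $(\mathrm L_J)$ if, for every residue $R$ of type $J$, every sign $\epsilon$, and every prenilpotent pair of distinct roots with $R\subset\epsilon a$ and $R\cap\epsilon b\neq\varnothing$, we have*
$$[U_a,U_b]\subset\langle U_c: c\in(a,b),\ R\subset\epsilon c\rangle.\tag{2}$$
*It satisfies* (L) *if it satisfies $(\mathrm L_J)$ for all $J$.*

This does not follow from the axioms: the non-linearizable examples of universal type in [B2, §3] violate it. For Levi decompositions under a linear form of (TRD1), see [Ré, 6.2.2].

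**1.B.1** PROPOSITION. — *Condition $(\mathrm L_J)$ holds if and only if, for each sign $\epsilon$, there is a decomposition $P_J^\epsilon=G_J\ltimes V^\epsilon$ in which $V^\epsilon$ contains all $U_a$ with $W_J\subset\epsilon a$.*

*Proof.* By symmetry we take $\epsilon=+$. For $y\in W$, put $y'=\mathrm{proj}_{W_J}y$ and choose a minimal gallery from $1$ to $y$ through $y'$. The roots crossed before $y'$ cut $W_J$. Those crossed afterwards contain $W_J$.

Assume $(\mathrm L_J)$. Then $U(1,y)=U(1,y')\ltimes U(y',y)$. By (F2), the resulting retractions combine to a retraction $U_+\to U_{J,+}$. Its kernel $V$ is the normal closure in $U_+$ of
$$V_0=\langle U_a:W_J\subset a\rangle .$$
Note that $N_J$ normalizes $V_0$, and that $H$ normalizes $V$.

We claim that $n_s$ normalizes $V$ for $s\in J$. By (F3), it suffices to show that $n_suxu^{-1}n_s^{-1}\in V$ for $u\in U_{a_s}$ and $x\in U_a$, where $W_J\subset a$. If $u=1$ or $\{a,a_s\}$ is prenilpotent, then $uxu^{-1}\in V_0$ and we are done.

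Otherwise $\{a,-a_s\}$ is prenilpotent and $u\ne1$. The rank one Bruhat decomposition gives $n_su=u'hv$ with $u'\in U_{a_s}$, $h\in H$ and $v\in U_{-a_s}$. By (2) we have $vxv^{-1}\in V_0$, and the claim follows.

Hence $G_J$ normalizes $V$ and $P_J^+=G_JV$. Moreover $G_J\cap V\subset U_{J,+}\cap V=1$.

Conversely, assume the decomposition exists. To prove (2), translate so that $1\in R\cap b$, and take $y\in(-a)\cap(-b)$. A commutator of elements of $U_a$ and $U_b$ lies in $V^+$. Write it as an ordered product over $(a,b)$ along the above gallery. The factors before $y'$ lie in $G_J$ and the others in $V^+$. So the product of the former is trivial. $\square$

**1.B.2** LEMMA. —

(i) *If $W_J$ is finite, then $(\mathrm L_J)$ holds.*

(ii) *Suppose that $G_I$ satisfies* (L) *and that $a,b$ cut a common residue of type $I$. Then (2) holds for this pair and all $R,\epsilon$ as in the definition.*

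(iii) *Condition* (L) *passes to Levi subgroups and to direct products.*

(iv) *A 2-spherical datum satisfies* (L) *if none of its rank two residues is the polygon of $B_2(2)$, $G_2(2)$, $G_2(3)$ or ${}^2F_4(2)$.*

*Proof.* (i). Take $\epsilon=+$ and $c\in(a,b)$. Then $c\cap R\supset b\cap R$. If $c$ did not contain $R$, both $b$ and $c$ would cut $R$. Roots of a finite Coxeter group all have the same cardinality, so we would get $c=b$.

(ii). Translate the common residue to $W_I$. Apply (L) in $G_I$ to $\mathrm{proj}_{W_I}R$, and use (1).

(iii). The first assertion is clear. In a product, root groups from different factors commute, and (ii) covers the other pairs.

(iv). Under this hypothesis each $U_{I,+}$ is generated by its simple root groups [A, AM]. Fix $J$, and let $V$ be the normal closure in $U_+$ of the $U_{a_t}$ with $t\notin J$. Then $U_+=U_{J,+}V$.

For $s\in J$ and $t\notin J$, let $V_{st}$ be the normal closure of $U_{a_t}$ in $U_{\{s,t\},+}$. It is the group $U^s$ of the rank two datum, so $n_s$ and $U_{a_s}$ normalize it. Hence $V$ is the normal closure in $U^s$ of the $V_{st}$, and $n_s$ normalizes $V$.

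Thus $V$ is normal in $P_J^+=G_JV$. The subgroup $V\cap G_J$ of $U_{J,+}$ is normal in $G_J$, so it is trivial by (F1). Finally let $W_J\subset a$. Then $U_a\subset nU_+n^{-1}$ for all $n\in N_J$. Its image in $P_J^+/V=G_J$ therefore lies in $\bigcap_n nU_{J,+}n^{-1}=1$. The negative sign is symmetric, and 1.B.1 applies. $\square$

**1.C** *Foundations.* — A *Moufang set* is a set $X$ with at least three points, together with permutation groups $(U_x)_{x\in X}$. Each $U_x$ fixes $x$, is simply transitive on the other points, and conjugates the $U_y$ according to its action on $X$. Marking an ordered pair of distinct points turns the group generated by the $U_x$ into a twin root datum of rank one. Every panel of a Moufang polygon carries a Moufang set.

DEFINITION. — *A* Moufang foundation *$\mathcal F$ of type $M$ consists of:*

(i) *a marked Moufang set $X_s$ for each $s\in S$;*

(ii) *for each pair with $3\le m_{st}<\infty$, a Moufang $m_{st}$-gon $\Pi_{st}$ with a marked apartment and a chamber $c$ in it;*

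(iii) *isomorphisms of $X_s$ and $X_t$ onto the two panels of $c$, each marked by $c$ and its neighbour in the apartment.*

*It is* finite *if all the $X_s$ are finite.*

The residues at the standard positive chamber of a twin root datum form its foundation. This depends only on the spherical Levi subgroups of rank at most two and their inclusions.

Let $U_s$ be the root group fixing the first marked point of $X_s$. Choose $1\ne e_s\in U_s$. Then $U_s$ and $n_s=m(e_s)$ act on every $\Pi_{st}$. Consider words $(u_1,\dots,u_k)$ with $u_i\in U_{s_i}$, where $s_1\cdots s_k$ is reduced.

We allow a subword of type $(s,t,s,\dots)$ and length $m_{st}$ to be replaced by the word of type $(t,s,t,\dots)$ which defines the same chamber $u_1n_su_2n_t\cdots c$ of $\Pi_{st}$. When $m_{st}=2$, the two letters are simply exchanged. The equivalence classes of words are the chambers of $\Delta(\mathcal F)$. An $s$-panel consists of a word which can be extended by a letter of type $s$, together with all these extensions.

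We use the following theorem on natural labellings, due to Ronan and Tits [RT; Ro, Chapter 7].

(F4) *If $\mathcal F$ is the foundation of a twin root datum, then its positive building is isomorphic to $\Delta(\mathcal F)$, for any choice of the $e_s$.*

The isomorphism sends a word to $u_1n_{s_1}\cdots u_kn_{s_k}B_+$.

## 2. Amalgamating twin root data

In this section $S=S_1\cup S_2$ and $S_0=S_1\cap S_2$, with $m_{st}=\infty$ for $s\in S_1\setminus S_0$ and $t\in S_2\setminus S_0$. We write $W_i=W_{S_i}$, so that $W=W_1*_{W_0}W_2$.

We are given twin root data $G_1$ and $G_2$ of types $M|_{S_1}$ and $M|_{S_2}$. They share their Levi subgroup $G_0$ of type $S_0$, hence also $H$, and both satisfy $(\mathrm L_{S_0})$. Their parabolic subgroups of type $S_0$ are written $P_i^\pm=G_0\ltimes V_i^\pm$. Throughout, $\{i,j\}=\{1,2\}$.

**2.A** *The tree of residues.* — Let $\mathcal T$ be the Bass-Serre tree of $W$. Its vertices are the residues of type $S_1$ or $S_2$, and its edges are those of type $S_0$. The edge $W_0$ joins $W_1$ to $W_2$. Removing it leaves two subtrees, the *side of $W_1$* and the *side of $W_2$*.

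The *support* $\mathcal T_a$ of a root $a$ consists of the vertices and edges which $a$ cuts. It is the fixed set of $r_a$, hence a nonempty subtree.

**2.B** *Definition of the group.* — Put $\Lambda_0=G_1*_{G_0}G_2$, and let $N_i$ be the subgroup $N$ of $G_i$. Since $N_i\cap G_0=N_0$, these subgroups generate $N=N_1*_{N_0}N_2$, and $N/H=W$.

Given a root $a$, choose a vertex $wW_i$ of $\mathcal T_a$ and a lift $n\in N$ of $w$. Put
$$U_a=nU_{w^{-1}a}n^{-1},$$
where $U_{w^{-1}a}$ is a root group of $G_i$. For a fixed vertex this does not depend on $w$ or $n$, because $N_i$ permutes the root groups of $G_i$. The two ends of an edge of $\mathcal T_a$ give the same group, because $G_1$ and $G_2$ induce the same root groups on $G_0$. As $\mathcal T_a$ is connected, $U_a$ is well defined. The group $N$ permutes the $U_a$ through its image $W$.

DEFINITION. — *The* amalgam *$\Lambda$ of the two data is the quotient of $\Lambda_0$ by the relations*
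$$[U_a,U_b]=1\quad\text{for all prenilpotent pairs with }\mathcal T_a\cap\mathcal T_b=\varnothing.\tag{3}$$

We must show that these relations cause no collapse. To this end we construct a group in which they hold.

**2.C** *Unipotent radicals.* — A *$G_0$-group* is a group on which $G_0$ acts by automorphisms.

**2.C.1** Put $Y_i=G_i/P_i^-$. Since $P_i^+\cap P_i^-=G_0$, the group $V_i^+$ is simply transitive on $P_i^+P_i^-/P_i^-$. Let $Y_i'$ be the complement of this orbit in $Y_i$. It is stable under $P_i^+$.

Let $A$ be a $G_0$-group. Let $P_i^-$ act on it through the projection $P_i^-\to G_0$, and form the induced free product
$$Q_i(A)=\mathop{\ast}_{y\in Y_i}A^y .$$
Thus $G_i$ acts on $Q_i(A)$ and permutes the factors as it permutes $Y_i$. The factor at the base point is $A$, with its given action of $P_i^-$. Put
$$K_i(A)=V_i^+\ltimes\Bigl(\mathop{\ast}_{y\in Y_i'}A^y\Bigr).$$
This is again a $G_0$-group. The factors of $Q_i(A)$ omitted here are the $vAv^{-1}$, one for each $v\in V_i^+$. Hence there is an isomorphism of $G_0$-groups
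$$V_i^+\ltimes Q_i(A)=K_i(A)*A.\tag{4}$$
Indeed, a homomorphism from either side amounts to an arbitrary pair of homomorphisms from $K_i(A)$ and from $A$.

**2.C.2** LEMMA. — *There are $G_0$-groups $A_1,A_2$ with $A_1\simeq K_1(A_2)$ and $A_2\simeq K_2(A_1)$.*

*Proof.* The constructions $K_i$ are functors which commute with direct limits of sequences. Put $A_i^{(0)}=1$ and $A_i^{(n+1)}=K_i(A_j^{(n)})$. Applying the functors repeatedly to the maps $1\to A_i^{(1)}$ gives maps $A_i^{(n)}\to A_i^{(n+1)}$. Take $A_i=\varinjlim A_i^{(n)}$. $\square$

**2.C.3** Fix such isomorphisms. Write $Q_i=Q_i(A_j)$ and put
$$E_i=G_i\ltimes Q_i,\qquad E_0=G_0\ltimes(A_1*A_2).$$
By (4), the subgroup $P_i^+\ltimes Q_i$ of $E_i$ is identified with $E_0$ for both values of $i$. So we may form
$$E=E_1*_{E_0}E_2 .$$
The inclusions $G_i\subset E_i$ define a homomorphism $\varphi:\Lambda_0\to E$. By construction, the following hold in $E$.

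- (a) $A_i$ contains $V_i^+$, and contains $gA_jg^{-1}$ for every $g\in G_i\setminus P_i^+P_i^-$.
- (b) $V_i^-$ centralizes $A_j$.
- (c) The $G_i$-conjugates of $A_j$ generate $Q_i$, and $G_i\cap Q_i=1$.

REMARK. — For the trees of [RR1, 3.B], the set $Y_i'$ is a single point, and $A_1,A_2$ are the two abelian free factors of $U_+$ used there.

**2.D** *Locating the root groups.* — We now determine where $\varphi$ sends the root groups.

**2.D.1** LEMMA. — *If $W_0\subset a$ and $\mathcal T_a$ lies on the side of $W_i$, then $\varphi(U_a)\subset A_i$.*

*Proof.* We use induction on the distance $d$ from the vertex $W_i$ to $\mathcal T_a$, for both values of $i$ at once. If $d=0$, then $U_a\subset V_i^+\subset A_i$.

Let $d>0$. Then $a$ does not cut $W_i$, so it contains $W_i$. The first edge from $W_i$ towards $\mathcal T_a$ is $wW_0$ for some $w\in W_i\setminus W_0$. The root $w^{-1}a$ contains $W_0$. Its support lies on the side of $W_j$, at distance $d-1$ from that vertex.

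By induction $\varphi(U_a)\subset nA_jn^{-1}$, where $n\in N_i$ lifts $w$. The Birkhoff decomposition and (F1) give $n\notin P_i^+P_i^-$, and (a) concludes the proof. $\square$

**2.D.2** LEMMA. — *The homomorphism $\varphi$ factors through $\Lambda$.*

*Proof.* Let $\{a,b\}$ be as in (3). The reflections $r_a$ and $r_b$ have disjoint fixed trees, so their product has infinite order. We may therefore assume $a\subset b$.

Consider the path from $\mathcal T_a$ to $\mathcal T_b$. After conjugating by $N$, we may assume that it starts at $W_i$ with the edge $W_0$. Then $a$ cuts $W_i$, and $\mathcal T_b$ lies on the side of $W_j$.

The root $b$ meets $W_i$ without cutting it. So $W_0\subset b$, and 2.D.1 gives $\varphi(U_b)\subset A_j$.

The root $a$ cuts no vertex on the side of $W_j$. Adjacent vertices intersect as subsets of $W$, so these vertices all lie in $a$ or all lie in $-a$. One of them is cut by $b$, hence meets $-b\subset -a$. Therefore they all lie in $-a$. In particular $W_0\subset -a$, so $U_a\subset V_i^-$. Now apply (b). $\square$

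**2.E** *Checking the axioms.* — We can now prove the gluing theorem.

THEOREM. — *With the images of $H$ and of the $U_a$, the group $\Lambda$ is a twin root datum of type $M$. The maps $G_i\to\Lambda$ are Levi embeddings. If $G_1$ and $G_2$ satisfy* (L)*, so does $\Lambda$.*

*Proof.* The composite $G_i\to\Lambda\to E$ is injective. Hence $G_i$ embeds in $\Lambda$, which gives (TRD0). Axioms (TRD2) and (TRD4) follow from 2.B.

Consider a prenilpotent pair. If the supports are disjoint, (TRD1) is given by (3). Otherwise both roots cut a common vertex, and (TRD1) holds in the corresponding conjugate of $G_1$ or $G_2$.

For (TRD3), let $s\in S_i$ and let $a$ be positive. If $a$ cuts $W_i$, then $U_a$ lies in the group $U_{i,+}$ generated by the positive root groups of $G_i$. Otherwise $W_i\subset a$. Let $wW_0$, with $w\in W_i$, be the first edge from $W_i$ towards $\mathcal T_a$. Lemma 2.D.1, applied to $w^{-1}a$, puts $\varphi(U_a)$ in a $G_i$-conjugate of $A_j$. Hence
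$$\varphi(U_+)\subset U_{i,+}\ltimes Q_i .$$
By (c), this group meets $G_i$ in $U_{i,+}$, which does not contain $U_{-a_s}$. So $U_{-a_s}\not\subset U_+$. The hypotheses and the presentation of $\Lambda$ are unchanged when all signs are reversed, so also $U_{a_s}\not\subset U_-$.

The last assertion follows from (3) and 1.B.2 (ii). $\square$

## 3. From 2-spherical types to arbitrary types

We apply the amalgam once for each infinite entry of the Coxeter matrix. This requires a compatibility with Levi subgroups.

**3.A** *Levi subgroups of an amalgam.* — Keep the notation of Sect. 2, and assume that $G_1,G_2$ satisfy (L). For $I\subset S$, let $\Lambda'$ be the amalgam of their Levi subgroups of types $I\cap S_1$ and $I\cap S_2$.

LEMMA. — *The inclusions of the factors induce a Levi embedding $\Lambda'\to\Lambda$.*

*Proof.* Since $W_I\cap W_i=W_{I\cap S_i}$, the tree of $W_I$ is a $W_I$-stable subtree of $\mathcal T$. If two reflections of $W_I$ fix a vertex of $\mathcal T$, they fix its projection to this subtree. So supports which are disjoint in the subtree are disjoint in $\mathcal T$.

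The relations (3) of $\Lambda'$ therefore hold in $\Lambda$. We obtain a homomorphism onto the Levi subgroup of type $I$. It respects root groups and induces the inclusion of Weyl groups. By the two Bruhat decompositions, its kernel lies in both standard Borel subgroups of $\Lambda'$, hence in $H$. But it is the identity on $H$. $\square$

**3.B** *Extending local data.* — Let $\mathcal K$ be a family of subsets of $S$, closed under taking subsets. A *coherent family* over $\mathcal K$ consists of a twin root datum $G_J$ of type $M|_J$ for each $J\in\mathcal K$, and Levi embeddings $G_I\to G_J$ for $I\subset J$, compatible with composition. In particular all the data share the group $H=G_\varnothing$. The Levi subgroups of any twin root datum form a coherent family.

THEOREM. — *Let $(G_J)$ be a coherent family over the 2-spherical subsets of $S$, each member satisfying* (L)*. Then there is a twin root datum of type $M$, satisfying* (L)*, whose family of 2-spherical Levi subgroups is $(G_J)$.*

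By 1.B.2 (iv), the hypothesis (L) is automatic when the four polygons listed there do not occur.

*Proof.* List the pairs $\{s,t\}$ with $m_{st}=\infty$ as $p_1,\dots,p_r$. Let $\mathcal K_k$ consist of the subsets of $S$ which contain none of $p_{k+1},\dots,p_r$. We are given a coherent family over $\mathcal K_0$. We extend it from $\mathcal K_{k-1}$ to $\mathcal K_k$, keeping (L).

Write $p_k=\{s,t\}$. A new member $J$ contains $s$ and $t$, while $J\setminus\{s\}$ and $J\setminus\{t\}$ are old members. Define $G_J$ as the amalgam of $G_{J\setminus\{s\}}$ and $G_{J\setminus\{t\}}$ over $G_{J\setminus\{s,t\}}$. By 2.E it has type $M|_J$ and satisfies (L).

Let $I\subset J$. If $I$ is old, map $G_I$ to $G_J$ through a factor containing it. When both factors contain it, the two maps agree. If $I$ is new, use 3.A. These maps are compatible with composition, since they are so on the old groups, which generate the new ones.

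Finally $S\in\mathcal K_r$. $\square$

COROLLARY. — *Let $G$ be a twin root datum of type $M'$ satisfying* (L)*, and let $M$ be obtained from $M'$ by replacing some off-diagonal entries by $\infty$. Then there is a twin root datum of type $M$ which has the same Levi subgroups as $G$ on all subsets that are 2-spherical for $M$.* $\square$

This is a twin analogue of M. Davis' covering construction for single buildings [D].

**3.C** *Right-angled and Fuchsian buildings.* — The simplest input for the last corollary is a direct product.

COROLLARY. — *Let $\Delta$ be a thick right-angled building. It belongs to a Moufang twinning if and only if its $s$-panels have a common cardinality $n_s$ for each $s$, and $n_s$ or $n_s-1$ is a prime power whenever $n_s$ is finite. The Moufang sets on the panels may be prescribed arbitrarily, subject to having these cardinalities.*

*Proof.* A twin root datum is transitive on the panels of each type. By [HKS] and [Sh], a finite Moufang set is either sharply 2-transitive or that of a rank one group of Lie type. Its cardinality is accordingly a prime power or a prime power plus one. This proves necessity.

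Conversely, all the stated cardinalities occur for Moufang sets. Use a projective line, or the affine group of $\mathbf F_n$ with its point stabilizers as root groups. Take the direct product of any chosen rank one data, and apply Corollary 3.B. The positive building obtained is $\Delta$, because a right-angled building with constant panel cardinalities of each type is determined by its type and these cardinalities [HP, Proposition 1.2]. $\square$

EXAMPLE. — Let $\Pi_1,\dots,\Pi_k$, with $k\ge2$, be arbitrary Moufang polygons, where $\Pi_i$ is an $m_i$-gon. Apply Corollary 3.B to the product of their twin root data. We get a Moufang twinning of Fuchsian buildings whose chamber has angles
$$\pi/m_1,\ \pi/2,\ \pi/m_2,\ \pi/2,\ \dots,\ \pi/m_k,\ \pi/2,$$
and whose links at the acute vertices are the $\Pi_i$. No relation between the polygons is needed. For instance, one may be an octonion plane and another a finite Ree octagon.

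## 4. Finite foundations

It remains to realize finite 2-spherical foundations by data satisfying (L). We use twisted Kac-Moody groups, following the method of Hée [H1] and Mühlherr [Mü2]. We give the details because (L) is needed over the smallest fields too.

**4.A** *Finite Moufang polygons.* — By [FS] (see also [TW, Chapter 34]), these are, up to duality, the polygons of the following groups. Here $q=p^e$ is a prime power. In the last line, $p=2$ and $e$ is odd.

| $m$ | polygon | first Moufang set | second Moufang set |
|---|---|---|---|
| 3 | $A_2(q)$ | $A_1(q)$ | $A_1(q)$ |
| 4 | $B_2(q)$ | $A_1(q)$ | $A_1(q)$ |
| 4 | ${}^2A_3(q)$ | $A_1(q)$ | $A_1(q^2)$ |
| 4 | ${}^2A_4(q)$ | $A_1(q^2)$ | ${}^2A_2(q)$ |
| 6 | $G_2(q)$ | $A_1(q)$ | $A_1(q)$ |
| 6 | ${}^3D_4(q)$ | $A_1(q)$ | $A_1(q^3)$ |
| 8 | ${}^2F_4(q)$ | $A_1(q)$ | ${}^2B_2(q)$ |

The Moufang sets $A_1(q)$, ${}^2A_2(q)$ and ${}^2B_2(q)$ have $1+q$, $1+q^3$ and $1+q^2$ points. Distinct symbols give non-isomorphic Moufang sets.

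An automorphism of one of these marked Moufang sets is the product of a diagonal and a field automorphism. When the group generated by the root groups is simple, this follows from the description of its automorphism group [GLS, 2.5.1]. The other cases are $A_1(2)$, $A_1(3)$, ${}^2A_2(2)$ and ${}^2B_2(2)$. There the normalizers in the symmetric groups are $S_3$, $S_4$, $\mathrm{AGL}_2(3)=\mathrm{P\Gamma U}_3(2)$ and $\mathrm{AGL}_1(5)$, and the assertion again holds.

The diagonal automorphisms of each polygon induce all pairs of diagonal automorphisms on its two marked panels. Indeed, an adjoint torus is the product of the tori attached to the orbits of simple roots. So the diagonal parts of the gluing maps can be absorbed into the polygons. Consequently:

(F5) *Up to isomorphism, the polygons of a finite foundation are those of the table, and its gluing maps are the standard ones composed with field automorphisms.*

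**4.B** *A Kac-Moody group with an automorphism.* — Let $\mathcal F$ be a finite foundation of irreducible 2-spherical type and rank at least two. By connectedness, all its Moufang sets have the same characteristic $p$.

**4.B.1** We attach to each $s$ a Dynkin diagram $I_s$.

- If $X_s=A_1(p^e)$, then $I_s=\mathbf Z/2e$, with no bonds.
- If $X_s={}^2A_2(p^e)$, then $I_s=\mathbf Z/4e$, with a simple bond between $i$ and $i+2e$.
- If $X_s={}^2B_2(2^e)$, then $I_s=\mathbf Z/2e$, with a double bond between $i$ and $i+e$. The Cartan entry $C_{i,i+e}$ is $-2$ for even $i$ and $-1$ for odd $i$.

Let $m_{st}\geq3$, with $s,t$ ordered as in the table. Then $|I_s|$ divides $|I_t|$. Join each $j\in I_t$ to its class in $I_s$. These bonds are simple, except for $B_2(q)$ and $G_2(q)$. In those cases they are double or triple, and all oriented as in $\Pi_{st}$.

We may also *shift* this set of bonds, by translating its ends in $I_s$ and in $I_t$ by two even integers. The shifts can be chosen independently for each pair $\{s,t\}$. They will be fixed in 4.C.2.

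We obtain a generalized Cartan matrix $C$ on $I=\bigsqcup_s I_s$. Each $I_s\cup I_t$ has finite type: for the seven lines of the table, its components have types $A_2$, $B_2$, $A_3$, $A_4$, $G_2$, $D_4$ and $F_4$. In particular $C$ is 2-spherical.

Put $\sigma(i)=i+1$ in each $I_s$. Put $d_i=p$ for even $i$, and $d_i=1$ for odd $i$. Then
$$d_i\,C_{\sigma i,\sigma j}=d_j\,C_{ij}.\tag{5}$$
For the double bonds inside an $I_s$ this follows from their definition. Every other bond joins nodes of equal parity, and $\sigma$ preserves its multiplicity and orientation.

**4.B.2** Let $\tilde G$ be the simply connected split Kac-Moody group of $C$ over $\overline{\mathbf F}_p$ [T1]. Denote its torus by $\tilde T$ and its Weyl group by $\tilde W$. Its simple roots and coroots satisfy $\alpha_j(h_i)=C_{ij}$, and its root groups for $\pm\alpha_i$ are parametrized by $x_{\pm i}$.

LEMMA. — *There is an automorphism $F$ of $\tilde G$ with*
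$$F(h_i(z))=h_{\sigma i}(z^{d_i}),\qquad F(x_{\pm i}(z))=x_{\pm\sigma i}(z^{d_i}).$$

*Proof.* For $|J|\le2$, the Levi subgroup $\tilde G_J$ is a connected reductive group. By (5) and the isogeny theorem [St], the formulas define a bijective isogeny $\tilde G_J\to\tilde G_{\sigma J}$. These isogenies agree on intersections. By [AM], a 2-spherical Kac-Moody group over an infinite field is the direct limit of its Levi subgroups of rank at most two. So they extend to an automorphism. $\square$

The automorphism $F$ induces $\sigma$ on $\tilde W$ and permutes the root groups accordingly. It permutes cyclically the simple factors attached to $I_s$, and likewise those attached to $I_s\cup I_t$ when $m_{st}\ge3$.

There are $2e$ such factors, where $q=p^e$ is the parameter of the Moufang set or polygon, except in the Suzuki and Ree cases, where there are $e$. In the first situation $F^{2e}$ acts on a factor as the $q$-Frobenius composed with the required diagram symmetry. In the second, $F^e$ is the exceptional isogeny whose square is the $q$-Frobenius. Hence the fixed groups are the finite groups of Lie type which define $X_s$ and $\Pi_{st}$.

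**4.C** *The twisted datum.* — Let $w_s$ be the longest element of $\tilde W_{I_s}$. By [H2] or [Mü1], the fixed group $\tilde W^\sigma$ is a Coxeter group on the $w_s$, and lengths in $\tilde W$ add along its reduced words. The same holds for each union of orbits. By 4.B.2, the order of $w_sw_t$ is $m_{st}$. So we identify $\tilde W^\sigma$ with $W$.

**4.C.1** We view real roots of $\tilde G$ both as vectors and as half-spaces of $\tilde W$. For a root $a$ of $W$, let $\tilde\Phi(a)$ be the set of real roots whose half-space meets $W$ in $a$. This set is $\sigma$-stable, and $\tilde\Phi(wa)=w\tilde\Phi(a)$.

The set $\tilde\Phi(a_s)$ consists of the positive roots of $I_s$. Indeed, these are the roots containing $1$ but not $w_s$, and the projection to $\tilde W_{I_s}$ maps $W$ onto $\{1,w_s\}$.

Let $\tilde U_a$ be generated by the root groups indexed by $\tilde\Phi(a)$. Put
$$U_a=\tilde U_a^F,\qquad H=\tilde T^F,\qquad G=\langle H,U_a:a\text{ a root of }W\rangle .$$

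PROPOSITION. — *This is a twin root datum with Weyl group $W$, and it satisfies* (L).

*Proof.* Axioms (TRD0) and (TRD4) are clear, and (TRD3) is inherited from $\tilde G$.

Let $1\ne u\in U_{a_s}$. Consider its Bruhat cell in $\tilde G_{I_s}$ for the negative Borel subgroup. This cell is $F$-stable and is not the trivial one, so it is the cell of $w_s$. Thus $u=u'nu''$ uniquely, with $u',u''\in\tilde U_{-a_s}$ and $n$ lifting $w_s$. By uniqueness the three factors are $F$-fixed. This gives (TRD2), with $m(u)=n$.

For commutators we linearize $\sigma$. Put $\lambda_i=\sqrt p/d_i$. By (5), the linear map $\alpha_i\mapsto\lambda_i\alpha_{\sigma i}$ conjugates the reflection of index $i$ to that of index $\sigma i$. So it commutes with $W$. In the dual of $\bigoplus\mathbf R\alpha_i$, the group $W$ therefore preserves
$$Z=\{z:\alpha_i(z)=\lambda_i\alpha_{\sigma i}(z)\text{ for all }i\}.$$
The simple roots of one orbit are positively proportional on $Z$. Hence all members of $\tilde\Phi(a)$ restrict to positive multiples of one linear form $f_a$.

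The product of the $\lambda_i$ over an orbit is $1$. So for each $J\subset S$ there is $z_J\in Z$ at which the simple roots of $I_J=\bigcup_{s\in J}I_s$ vanish and the others are positive. We claim that

$$wW_J\text{ lies in }a,\text{ is cut by }a,\text{ or lies in }-a,\quad\text{according as }f_a(wz_J)>0,\ =0,\text{ or }<0.\tag{6}$$

We may take $w=1$. The point $z_J$ lies in the closure of every chamber indexed by $W_J$, which settles the two nonzero cases. If $f_a(z_J)=0$, the members of $\tilde\Phi(a)$ cut $\tilde W_{I_J}$. Projection to this residue commutes with $\sigma$, so it maps $W$ into $W_J$. By (1), $a$ cuts $W_J$.

Now let $\{a,b\}$ be prenilpotent with $a\neq b$. The forms $f_a,f_b$ are independent by (6). Let $\Psi$ be the set of real roots whose restrictions to $Z$ lie in the cone
$$\mathcal C=\mathbf R_{>0}f_a+\mathbf R_{>0}f_b .$$
Choose a minimal gallery of $W$ from $x\in a\cap b$ to $y\in(-a)\cap(-b)$, crossing $c_1,\dots,c_k$. It refines to a minimal gallery of $\tilde W$ which crosses $\tilde\Phi(c_1),\dots,\tilde\Phi(c_k)$ in turn. Every member of $\Psi$ contains $x$ but not $y$. So $\Psi$ is the union of the $\tilde\Phi(c_l)$ with $f_{c_l}\in\mathcal C$.

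In $\tilde G$, the commutation relation of a prenilpotent pair $\{\alpha,\beta\}$ involves only roots $k\alpha+l\beta$ with $k,l>0$. Hence the ordered product of the $\tilde U_{c_l}$ with $f_{c_l}\in\mathcal C$ is a group. It is normalized by $\tilde U_a$ and $\tilde U_b$, and contains their commutator. By unique factorization, its $F$-fixed elements have $F$-fixed factors. Therefore
$$[U_a,U_b]\subset\langle U_c:f_c\in\mathcal C\rangle .$$
By (6) for $J=\varnothing$, these roots $c$ belong to $(a,b)$. This is (TRD1).

Finally, suppose $R=wW_J$ lies in $\epsilon a$ and meets $\epsilon b$. Then $\epsilon f_a(wz_J)>0$ and $\epsilon f_b(wz_J)\geq0$. So $\epsilon f_c(wz_J)>0$ whenever $f_c\in\mathcal C$. This is (L). $\square$

**4.C.2** LEMMA. — *For suitable shifts, the foundation of $G$ is isomorphic to $\mathcal F$.*

*Proof.* By 4.B.2 it has the right Moufang sets and polygons. Let $\tau_s$ be the automorphism $x_{\pm i}(z)\mapsto x_{\pm(i+2)}(z)$ of the semisimple group of type $I_s$. On that group, $F^2$ is the composite of $\tau_s$ and the $p$-Frobenius. So $\tau_s$ acts on the $F$-fixed points as the inverse of the $p$-Frobenius. It therefore generates the field automorphisms of $X_s$.

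Shift the bonds between $I_s$ and $I_t$ by $(2k,2l)$. The two translations form an isomorphism from the unshifted diagram on $I_s\cup I_t$ to the shifted one. It commutes with $\sigma$ and preserves the $d_i$. So it induces an isomorphism of polygons, which acts on the marked panels by $\tau_s^k$ and $\tau_t^l$.

Thus the two gluing maps of each polygon can be changed by arbitrary field automorphisms, without affecting the other polygons. Now apply (F5). $\square$

**4.D** *The classification.* — We return to an arbitrary Coxeter matrix $M$.

THEOREM. — *Every finite Moufang foundation of type $M$ is the foundation of a twin root datum of type $M$. A locally finite building of type $M$ belongs to a Moufang twinning if and only if it is isomorphic to $\Delta(\mathcal F)$ for a finite Moufang foundation $\mathcal F$ of type $M$.*

*Proof.* Let $M'$ be obtained from $M$ by replacing each $\infty$ by $2$. A foundation carries no data for pairs with $m_{st}\in\{2,\infty\}$. So a finite foundation $\mathcal F$ of type $M$ is also one of type $M'$.

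Consider the connected components of the diagram of $M'$. A component with one vertex is realized by the rank one datum of its Moufang set. Any other component is realized by 4.C. All these data satisfy (L). Their direct product has type $M'$, has foundation $\mathcal F$, and satisfies (L) by 1.B.2. Corollary 3.B now gives a datum of type $M$ with the same foundation.

By (F4), the positive building of this datum is $\Delta(\mathcal F)$.

Conversely, let a locally finite building belong to a Moufang twinning. After reversing signs if necessary, it is the positive building of a twin root datum. The foundation $\mathcal F$ of this datum is finite, and (F4) identifies the building with $\Delta(\mathcal F)$. $\square$

COROLLARY. — *Let $(q_s)_{s\in S}$ be integers $\geq2$. There is a Moufang twinning of type $M$ whose $s$-panels have $1+q_s$ chambers if and only if there are Moufang sets $X_s$ with $1+q_s$ points such that, whenever $3\le m_{st}<\infty$, the sets $X_s$ and $X_t$ are, in some order, those on a line of table* 4.A *with $m=m_{st}$.* $\square$
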